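\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
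\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Proj}{Proj}

\title{Finiteness of fibrations on Calabi--Yau manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kawamata--Morrison cone conjecture predicts that a Calabi--Yau manifold has finitely many fibrations up to automorphisms. We prove, in every dimension, that a Calabi--Yau manifold containing only finitely many uniruled divisors has finitely many fibrations up to birational automorphisms, and finitely many with regular general fibre up to automorphisms. On an arbitrary Calabi--Yau manifold, we obtain finiteness up to birational automorphisms for the fibrations whose general fibre has an abelian factor or a symplectic factor with $b_2\geq5$. Calabi--Yau fibres are handled by a theorem of de Franchis type valid on every projective manifold, which requires neither the boundedness of the fibres nor the cone conjecture for them.
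\end{abstract}

\maketitle

\section{Introduction}

The fibrations of a projective manifold correspond to faces of its nef cone that contain no big class. When the canonical class is trivial there can be infinitely many of them, as elliptic K3 surfaces show. The cone conjecture of Morrison and Kawamata \cite{Mor,Kaw} attributes this entirely to symmetry. In Totaro's formulation \cite{Tot}, it contains the following statement.

\begin{conj}\label{conj}
A projective manifold $X$ with $K_X\equiv0$ has only finitely many fibrations $X\to S$, up to $\Aut(X)$ and isomorphisms of the base.
\end{conj}

The cone conjecture is known for abelian varieties \cite{PS} and for irreducible holomorphic symplectic manifolds \cite{Mar,AV}. Gachet \cite{Gac} extended it to finite quotients of products of such varieties, and Faucher \cite{Fau}, building on Li's work \cite{Li}, treated fibrations with these quotients as fibres. The third kind of factor in the Beauville--Bogomolov decomposition, the Calabi--Yau manifolds, is absent from these results.

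For Calabi--Yau threefolds, the study of Conjecture \ref{conj} goes back to Oguiso \cite{Ogu} and Oguiso--Sakurai \cite{OS}. In higher dimension the natural approach is through boundedness. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} bound Calabi--Yau varieties fibred in abelian varieties, or in symplectic varieties of a fixed deformation class. Serebrennikov \cite{Ser} shows that polarisations of given volume form finitely many orbits. This approach stops at Calabi--Yau fibres of dimension at least three, for which neither boundedness nor the cone conjecture is available in general. Our main theorem allows such fibres.

A prime divisor is \emph{fibral} for $f:X\to S$ if its image is a divisor of $S$ which is also dominated by some other prime divisor. A fibration is \emph{maximal} if it does not factor through a fibration with fibres of smaller dimension. The \emph{factors} of a $K$-trivial manifold are those of its Beauville--Bogomolov decomposition, and $q$ denotes the irregularity.

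\begin{thmx}\label{thmA}
Let $X$ be a Calabi--Yau manifold of dimension $n$ and let $Z\subsetneq X$ be a Zariski closed subset. Let $\mathcal F$ be the set of fibrations $h$ of $X$, with general fibre $F$, that satisfy at least one of the following conditions.
\begin{enumerate}[(i)]
\item Every fibral divisor of $h$ is contained in $Z$.
\item Some factor of $F$ is an abelian variety, or an irreducible holomorphic symplectic manifold with $b_2\geq5$.
\item The fibration $h$ is maximal and $\dim F>n/2$.
\end{enumerate}
Then the fibrations of $X$ that factor through a member of $\mathcal F$ are finite in number up to $\Bir(X)$. Moreover, the fibrations satisfying \textup{(i)} with $q(F)=0$, and those for which all factors of $F$ are as in \textup{(ii)}, are finite in number up to $\Aut(X)$.
\end{thmx}

Fibral divisors on a Calabi--Yau manifold are uniruled. We thus obtain a statement with no hypothesis on the fibrations.

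\begin{corx}\label{corB}
Let $X$ be a Calabi--Yau manifold of any dimension that contains only finitely many uniruled prime divisors. Then $X$ has finitely many fibrations up to $\Bir(X)$. In particular, only finitely many varieties occur as their bases. The fibrations whose general fibre has irregularity zero are finite in number up to $\Aut(X)$.
\end{corx}

The Calabi--Yau fibres are controlled by the following result, which involves no group and no assumption on the canonical class.

\begin{thmx}\label{thmC}
Let $X$ be a projective manifold and let $Z\subsetneq X$ be a Zariski closed subset. Up to birational modification of the base, there are only finitely many fibrations of $X$ whose general fibre has irregularity zero and whose fibral divisors are contained in $Z$.
\end{thmx}

Both hypotheses are needed. For the first, consider the square of an elliptic curve. For the second, consider a rational surface with infinitely many conic bundle structures.

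To prove Theorem \ref{thmC}, we take the Zariski closure in $N^1(X)_\C$ of the classes defining infinitely many fibrations, and we differentiate the cohomological equations that they satisfy. This is in the spirit of the use of the cubic hypersurface of a Calabi--Yau threefold in \cite{Wil,Ogu}. For condition (ii), we adapt the Hodge-theoretic method of \cite{EFGMS} to quotients of products, using Zarhin's trick and a lattice analogue of the kind used in \cite{Cha,She}. Finally, we descend along the base by means of F.~Xu's cone theorem for rationally connected pairs. This step is modelled on his lifting argument \cite[Lemma 2.7]{Xu}.

We do not prove Conjecture \ref{conj} in full, and we say nothing about birational contractions. Apart from the difference between $\Bir(X)$ and $\Aut(X)$, one situation is left open. It consists of infinitely many maximal fibrations of relative dimension between $3$ and $n/2$, whose fibral divisors are Zariski dense in $X$, and whose general fibres have only Calabi--Yau factors or hypothetical symplectic factors with $b_2\leq4$.

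Theorem \ref{thmC} uses only classical results. Theorem \ref{thmA} relies on the preprints quoted in Section \ref{ss:inputs}, including the recently announced existence of good minimal models.

\subsection*{Organization}
Section \ref{s:prel} collects the birational constructions and the finiteness theorems that we use. Theorem \ref{thmC} is proved in Section \ref{s:isol}. In Section \ref{s:pol} we construct polarisations of bounded volume on fibres with abelian and symplectic factors. Section \ref{s:orbits} converts such bounds into finiteness of orbits. Theorem \ref{thmA} and Corollary \ref{corB} are proved in Section \ref{s:proof}.

\subsection*{Conventions}
We work over $\C$. A \emph{Calabi--Yau manifold} is a simply connected projective manifold $X$ of dimension $n\geq3$ with $K_X\sim0$ and $H^0(X,\Omega^p_X)=0$ for $0<p<n$. A \emph{fibration} is a surjective morphism $X\to S$ with connected fibres between normal projective varieties, with $0<\dim S<\dim X$. Fibrations that differ by an isomorphism of their bases are identified. K3 surfaces count as irreducible holomorphic symplectic manifolds.

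\section{Preliminaries}\label{s:prel}

In this section $X$ is a Calabi--Yau manifold of dimension $n$.

\subsection{Rational fibrations}
A \emph{minimal model} of $X$ is a small $\Q$-factorial projective modification $X\dashrightarrow X'$. We identify Weil divisors on all minimal models. Every element of $\Bir(X)$ is an isomorphism in codimension one.

\begin{defn}
A \emph{rational fibration} is a composite $g:X\dashrightarrow X'\to S$, where $X'$ is a minimal model and $X'\to S$ is a fibration. Its general fibre $F$ is that of $X'\to S$. Two rational fibrations are \emph{birationally equivalent} if they define the same subfield of $\C(X)$. We say that $g$ has \emph{degree at most $v$} if there is a Weil divisor $L$ with $0<\vol(L|_F)\leq v$.
\end{defn}

The group $\Bir(X)$ acts on rational fibrations by precomposition. Birationally equivalent rational fibrations have general fibres that are isomorphic in codimension one, so they satisfy the same degree bounds. The base of a rational fibration is rationally connected by \cite[Theorem 14]{KL}.

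\begin{lem}\label{lem:base}
Let $g:X\dashrightarrow X'\to S$ be a rational fibration and let $S_1$ be a normal projective variety birational to $S$. Assume that every prime divisor of $S_1$ is dominated by a prime divisor of $X$. Then $X\dashrightarrow S_1$ is a rational fibration.
\end{lem}

\begin{proof}
Resolve the map by $p:W\to X'$ and $p_1:W\to S_1$. Let $H$ be a general very ample divisor on $S_1$, and put $D=p_*p_1^*H$. This divisor is movable and vertical over $S$.

A rational function $\varphi$ with $\operatorname{div}\varphi+mD\geq0$ has no pole on the general fibre, so it lies in $\C(S_1)$. If a prime divisor $Y\subset X'$ dominates a prime divisor $P\subset S_1$, then $\ord_Y$ restricts to $e\ord_P$ for some $e>0$, and $\ord_YD=e\ord_PH$. Hence $\varphi\in H^0(S_1,mH)$. The converse is clear, so $R(X',D)=R(S_1,H)$.

Since $D$ is bounded above by the pull-back of an ample divisor of $S$, we have $\kappa(D)=\kappa_\sigma(D)=\dim S$. By \cite[Theorem 4.3]{GL}, the klt pair $(X',\epsilon D)$ has a good minimal model for small rational $\epsilon>0$. No divisor is contracted, because $D$ is movable. On this model, $D$ defines the required morphism to $\Proj R(X',D)=S_1$.
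\end{proof}

\begin{lem}\label{lem:extend}
Let $X'\to S$ be a fibration on a minimal model. Every contraction of the generic fibre $X'_\eta$ onto a variety of smaller dimension is induced by morphisms $X''\to S'\to S$, where $X''$ is a minimal model and $X''\to S'$ is a fibration.
\end{lem}

\begin{proof}
Embed the target in a projective space over $\C(S)$. This gives a movable linear system on $X'$ whose restriction to $X'_\eta$ is free and defines the contraction. Let $D$ be a general member. By \cite[Theorem 2.12]{HX}, the pair $(X',\epsilon D)$ has a good minimal model $X''$ over $S$. It is a small modification since $D$ is movable. Take for $S'$ the ample model of $D$ over $S$.
\end{proof}

For a rational fibration with base $S$, the canonical bundle formula \cite{Amb,Kol} reads
\begin{equation}\label{eq:cbf}
K_S+B_S+M_S\sim_\Q0 .
\end{equation}
Here $B_S\geq0$, and $(S,B_S+M_S)$ is a generalised klt pair. The b-divisors $B$ and $M$ depend only on the birational equivalence class of the rational fibration. The moduli part $M$ is the canonical extension of the Hodge line bundle of the fibres, and it is nef and abundant on a sufficiently high model.

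\subsection{Boundedness and finiteness theorems}\label{ss:inputs}

We state the results that we use, restricted to the cases needed.

\begin{thm}[Theorems 3 and 4 of \cite{Ser}]\label{thm:ser}
Fix $v\in\Q$. The classes of big movable Weil divisors of volume $v$ on $X$ form finitely many $\Bir(X)$-orbits. The classes of nef and big Cartier divisors of volume $v$ form finitely many $\Aut(X)$-orbits.
\end{thm}

\begin{thm}[\cite{JJZ}; see also \cite{Zhu}]\label{thm:jjz}
Fix $n,v,r$. Consider fibrations $g:V\to S$, where $V$ has dimension $n$, canonical singularities and $K_V\sim0$. Assume that there are a $g$-ample Weil divisor of volume at most $v$ on the general fibre $F$, and a very ample divisor $H$ on $S$ with $H^{\dim S}\leq r$. Then the pairs $(V,g^*H)$, with $H$ general in its linear system, are log bounded in codimension one. Those with $q(F)=0$ are log bounded.
\end{thm}

\begin{thm}[\cite{EFGMS}]\label{thm:efgms}
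Irreducible Calabi--Yau varieties of dimension $n$ fibred in abelian varieties are birationally bounded, together with their fibrations. In particular, the rational fibrations of $X$ whose general fibre is an abelian variety have bounded degree.
\end{thm}

\begin{thm}[Theorem 1.2 and Corollary 1.3 of \cite{EM}]\label{thm:em}
The SYZ conjecture holds for irreducible holomorphic symplectic manifolds. Those of a given dimension with $b_2\geq5$ form finitely many deformation classes.
\end{thm}

\begin{thm}[Theorem 1.3 of \cite{Xu}]\label{thm:xu}
Let $(T,\Delta)$ be a projective $\Q$-factorial klt pair with $K_T+\Delta\sim_\Q0$ and $T$ rationally connected. Then $T$ has finitely many small $\Q$-factorial modifications up to $\PsAut(T,\Delta)$, and finitely many contractions up to $\Aut(T,\Delta)$.
\end{thm}

In \cite{Xu}, the last theorem is deduced from the existence of good minimal models. That existence was announced by OpenAI (see \cite[Section 1]{Xu}), and a proof also appears in \cite{LA}.

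\begin{lem}\label{lem:bddbase}
For every $b$ there is a constant $r=r(n,b)$ with the following property. Let $X\dashrightarrow S$ be a rational fibration whose general fibre is smooth, with middle Betti number at most $b$, and put $k=\dim S$. Then $S$ is isomorphic in codimension one to a normal projective variety $S_1$ with a very ample divisor $H$ such that
\[H^k\leq r\qquad\text{and}\qquad M_{S_1}\cdot H^{k-1}\leq r.\]
Moreover, $X\dashrightarrow S_1$ is a rational fibration.
\end{lem}

\begin{proof}
The coefficients of $B_S$ lie in a fixed DCC set by \cite{HMX}. A bounded multiple of $M$ is b-Cartier by \cite[Theorem 3.1]{FM}. Hence $(S,B_S+M_S)$ is generalised $\epsilon$-lc for a fixed $\epsilon>0$, by \cite[Lemma 2.48]{Bir19}.

Rationally connected varieties underlying generalised $\epsilon$-lc Calabi--Yau pairs of fixed dimension are bounded in codimension one \cite{Bir23b}. This gives $S_1$ and $H$ with $H^k$ bounded. By \eqref{eq:cbf} and adjunction on a general curve section,
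\[M_{S_1}\cdot H^{k-1}\leq-K_{S_1}\cdot H^{k-1}\leq2+(k-1)H^k.\]
The last assertion follows from Lemma \ref{lem:base}.
\end{proof}

\section{Fibrations with prescribed fibral divisors}\label{s:isol}

In this section $X$ is an arbitrary projective manifold with an ample divisor $A$, and products of classes are taken in $H^*(X,\C)$.

Let $f:X\to S$ be a fibration with $\dim S=k$ and general fibre $F$ of dimension $d$. Let $N=f^*H$, with $H$ very ample. Then $N^{k+1}=0$, the class $N^k$ is a positive multiple of $[F]$, and $N^kY=0$ for every vertical divisor $Y$.

Let $C\subset S$ be a general complete intersection curve of members of $|H|$. Its preimage $X_C$ is smooth, of class $N^{k-1}$. Cutting $X_C$ by $d-1$ general members of a very ample multiple of $A$ gives a smooth surface $Q$ with a morphism $Q\to C$ with connected fibres. Every component of a reducible fibre of $X_C\to C$ meets $Q$ in a reduced curve, and distinct components give curves without common components.

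\begin{lem}\label{lem:tangent}
Assume that $q(F)=0$. Let $\beta\in N^1(X)_\Q$ satisfy
\[N^k\beta=0,\qquad N^{k-1}\beta\,Y=0\quad\text{for every fibral divisor }Y.\]
Then $N^{k-1}\beta\in\Q N^k$.
\end{lem}

\begin{proof}
The first equation gives $\beta|_F\cdot A^{d-1}=0$ and, if $d\geq2$, also $\beta|_F^2\cdot A^{d-2}=0$. By the Hodge index theorem, $\beta|_F\equiv0$. Since $q(F)=0$, a multiple of $\beta$ is represented by a line bundle which is trivial on the generic fibre. We may therefore represent $\beta$ by a vertical $\Q$-divisor.

Let $Y$ be a vertical prime divisor which is not fibral. We claim that $N^{k-1}Y\in\Q N^k$. If $f(Y)$ has codimension at least two, then $N^{k-1}Y=0$. Otherwise $P=f(Y)$ is a divisor, and $f^*P=eY$ over a neighbourhood of a general point of $P$, for some $e>0$. The curve $C$ meets $P$ only at such points. Thus $eY|_{X_C}$ is a sum of fibres, which proves the claim.

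By the claim and the two hypotheses, $N^{k-1}\beta Y=0$ for every vertical prime divisor $Y$. Hence $N^{k-1}\beta^2=0$, and the vertical divisor $\beta|_Q$ has self-intersection zero. By Zariski's lemma it is a rational combination of fibres of $Q\to C$. Comparing coefficients, we see that $\beta|_{X_C}$ is a rational combination of fibres of $X_C\to C$. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $f_j:X\to S_j$ is an infinite sequence of pairwise birationally inequivalent fibrations as in the statement. The set $Z$ contains finitely many prime divisors. After passing to a subsequence, all the $S_j$ have the same dimension $k$, and all the $f_j$ have the same fibral divisors $Y_1,\dots,Y_m$, possibly with $m=0$. Let $N_j$ be the pull-back of a very ample divisor on $S_j$, and let $F_j$ be a general fibre.

\smallskip
\emph{Step 1. The classes $N_j^k$ are pairwise non-proportional.}
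If $N_i^k$ and $N_j^k$ are proportional, then $N_i\cdot[F_j]=0$. Hence $f_i$ contracts $F_j$. The general fibres of both maps are irreducible of the same dimension, so they coincide, and $i=j$.

\smallskip
\emph{Step 2. We find a tangent vector.}
Take the Zariski closure of $\{N_j\}$ in $N^1(X)_\C$, and let $\Sigma$ be an irreducible component containing infinitely many $N_j$. The points $N_j\in\Sigma$ are dense in $\Sigma$. Consequently $\Sigma$ is defined over $\Q$, and every $x\in\Sigma$ satisfies
\begin{equation}\label{eq:sigma}
x^{k+1}=0,\qquad x^kY_1=\dots=x^kY_m=0.
\end{equation}
By Step 1, the rational map
\[\Phi:\Sigma\dashrightarrow\mathbb P\big(H^{2k}(X,\C)\big),\qquad x\longmapsto[x^k],\]
is not constant. So there is a dense open subset of $\Sigma$ on which $\Sigma$ is smooth and $d\Phi\neq0$. It contains some $N=N_j$. The tangent space $T_N\Sigma$ is defined over $\Q$, and therefore contains a rational vector $\beta$ with $d\Phi_N(\beta)\neq0$. This means that
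\begin{equation}\label{eq:moves}
N^{k-1}\beta\notin\C N^k.
\end{equation}

\smallskip
\emph{Step 3. Conclusion.}
Differentiating \eqref{eq:sigma} at $N$ in the direction $\beta$ gives $N^k\beta=0$ and $N^{k-1}\beta Y_i=0$ for all $i$. Lemma \ref{lem:tangent}, applied to $f_j$, contradicts \eqref{eq:moves}.
\end{proof}

\begin{lem}\label{lem:uniruled}
If $K_X\equiv0$, then every fibral divisor $Y$ is uniruled.
\end{lem}

\begin{proof}
Let $c\in C\cap f(Y)$, and let $Y_c$ be a component of $Y\cap f^{-1}(c)$. The fibre of $X_C\to C$ over $c$ is reducible, so Zariski's lemma gives $Y_c^2\cdot A^{d-1}<0$ on $X_C$. The class $K_{X_C}$ is numerically trivial on fibres. By adjunction, the dualising sheaf of $Y_c$ has negative degree with respect to $A$. Since the conductor is effective, so does the canonical class of a resolution. Hence $Y_c$ is uniruled by \cite{MM}. As $c$ is general in $f(Y)$, the divisor $Y$ is uniruled.
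\end{proof}

\begin{rmk}
If the fibral divisors are allowed to vary, only the first equation of \eqref{eq:sigma} survives. Differentiating it twice and multiplying by a vertical divisor $Y$ gives $N^{k-1}\beta^2Y=0$. This restricts the reducible fibres, but we have not been able to derive finiteness from it.
\end{rmk}

\section{Polarisations on fibres with abelian and symplectic factors}\label{s:pol}

From now on, $X$ is again a Calabi--Yau manifold of dimension $n$. We say that a projective manifold is \emph{of split type} if it has a finite \'etale cover $A\times Y_1\times\dots\times Y_m$, where $A$ is an abelian variety and the $Y_i$ are irreducible holomorphic symplectic manifolds with $b_2\geq5$. We allow $A=0$ or $m=0$. By Theorem \ref{thm:em}, the Betti numbers of such a manifold are bounded in terms of its dimension. In this section, ``bounded'' means bounded in terms of $n$.

\begin{prop}\label{prop:pol}
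The rational fibrations of $X$ whose general fibre $F$ is of split type, with $q(F)=0$, have bounded degree.
\end{prop}

We need a lemma on monodromy groups. Fix a unimodular symplectic lattice $W$, or a quadratic lattice $W$ of signature $(2,s)$ with $s\geq3$. Let $G$ be its isometry group, and let $\cD$ be the corresponding period domain, of weight one or of K3 type. The \emph{Hodge line bundle} is $\det F^1$ in the first case and $F^2$ in the second.

Let $V\to C^\circ$ be a smooth projective morphism with connected fibres onto a smooth curve. Consider an integral variation of Hodge structure of this type on $V$ whose monodromy along the fibres is finite. After a finite \'etale cover of $V$, it descends to a finite cover $C'$ of $C^\circ$ and has unipotent local monodromies. Its \emph{Hodge degree} is the degree of the canonical extension of the Hodge line bundle on $C'$, divided by $\deg(C'/C^\circ)$. This number is non-negative.

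\begin{lem}\label{lem:monodromy}
The monodromy groups of all such variations with Hodge degree at most $c$ lie in finitely many conjugacy classes of subgroups of $G$.
\end{lem}

\begin{proof}
Fix a neat normal subgroup $G'\subset G$ of finite index $e$. Let $V'\to V$ be the connected cover corresponding to the preimage of $G'$, and let $V'\to C'\to C^\circ$ be the Stein factorisation. Then $\deg(C'/C^\circ)\leq e$. The monodromy along the fibres of $V'\to C'$ is trivial, so the period map descends to $\varphi:C'\to G'\backslash\cD$. By \cite{Bor}, it extends to a morphism from the completion of $C'$ to the Baily--Borel compactification. Its degree with respect to the ample Hodge line bundle is at most $ec$.

If $\varphi$ is constant, then the monodromy group fixes a point of $\cD$ and is finite. An arithmetic group has finitely many conjugacy classes of finite subgroups, so this case is settled.

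Otherwise let $E\subset G'\backslash\cD$ be the closure of the image of $\varphi$. Both $\deg E$ and $\deg\varphi$ are bounded in terms of $W$ and $c$. Let $\widetilde E\subset\cD$ be the irreducible component of the preimage of $E$ that contains the image of the lifted period map, and let $G_E\subset G$ be its stabiliser. The monodromy group is contained in $G_E$.

The group $G_E\cap G'$ is the image of the fundamental group of the normalisation of $E$. The image of $\pi_1(C')$ has index at most $\deg\varphi$ in it. Thus $G_E$ is finitely generated, and the monodromy group has index at most $e\deg\varphi$ in $G_E$.

The curves $E$ belong to a bounded family. Stratify its parameter space so that, on each stratum, the normalisations form a topologically locally trivial family and the stabiliser of $E$ in $G/G'$ is constant. The conjugacy class of $G_E$ is then constant on each connected stratum. Finally, a finitely generated group has finitely many subgroups of bounded index.
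\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pol}]
Let $g:X'\to S$ be the fibration. Take $S_1$ and $H$ as in Lemma \ref{lem:bddbase}. Let $U$ be a common smooth open subset of $S$ and $S_1$ over which $g$ is smooth, and put $X_U=g^{-1}(U)$.

We use the following standard fact. The N\'eron--Severi group of a very general fibre of a smooth projective family is that of the geometric generic fibre, and monodromy acts on it as the Galois group does.

\smallskip
\emph{Step 1. A family of split covers.}
Consider the minimal split cover $A_0\times Y$ of $F$, where $Y=\prod Y_i$ \cite{Bea}. Its Galois group embeds in $\GL(H^1(A_0,\Z))\times\Aut(Y)$. The automorphisms of $Y_i$ acting trivially on $H^2$ form a finite group, which is a deformation invariant \cite[Theorem 2.1]{HT}. By Theorem \ref{thm:em} and Minkowski's bound on finite subgroups of $\GL_N(\Z)$, the degree $e$ of the cover is bounded.

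The subgroup of $\pi_1(F)$ generated by the $e$-th powers is characteristic and of bounded index. It defines a cover $\widetilde F=A\times Y$. The corresponding covers of the pointed fibres $(g^{-1}(g(x)),x)$ form a smooth projective family over $X_U$. Let $\pi=\pi_1(X_U,x)$, with $x$ very general. It acts on
\[H^2(\widetilde F,\Z)=\textstyle\bigwedge^2H^1(A,\Z)\oplus\bigoplus_i\Lambda_i,\qquad \Lambda_i=H^2(Y_i,\Z).\]
It preserves the first summand and permutes the lattices $\Lambda_i$, with their Beauville--Bogomolov forms. Let $\pi_i$ be the stabiliser of $\Lambda_i$, a subgroup of index at most $m$.

The image of $\pi_1(F)$ in $\pi$ acts by deck transformations. Hence a $\pi$-invariant rational class comes from a monodromy-invariant class on $F$. By the global invariant cycle theorem \cite{Del}, that class comes from a resolution of $X'$. Since $h^{2,0}(X)=0$, we conclude that
\begin{equation}\label{eq:hodge}
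\text{every $\pi$-invariant class in $H^2(\widetilde F,\Q)$ is of type $(1,1)$.}
\end{equation}
Summing over cosets, the same holds for the $\pi_i$-invariant classes in $\Lambda_i$.

\smallskip
\emph{Step 2. The modules $H^1(A,\Z)$ and $\Lambda_i$ have finitely many possible monodromy groups, up to conjugacy in the general linear group over $\Z$.}
Let $C\subset S_1$ be a general complete intersection curve of members of $|H|$, and put $C^\circ=C\cap U$ and $V=g^{-1}(C^\circ)$. By the Lefschetz theorem for quasi-projective varieties, $\pi_1(V)\to\pi$ is surjective. We may therefore compute monodromy on $V$, or on the covers of $V$ defined by the $\pi_i$.

The line $H^0(\widetilde F,K_{\widetilde F})$ is the product of $\det H^{1,0}(A)$ and of positive powers of the lines $H^{2,0}(Y_i)$. Its degree over $C$ is $M_{S_1}\cdot C$, which is bounded. Each factor has non-negative degree, so each has bounded degree.

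By Zarhin's trick, the variation
\[W=\big(H^1(A,\Z)\oplus H^1(A^\vee,\Z)\big)^{4}\]
carries a principal polarisation. It has bounded Hodge degree, and $W_\Q\simeq H^1(A,\Q)^{8}$.

For $\Lambda_i$, choose a $\pi_i$-invariant ample class $\ell$. Give $\Z^5$ the negative of the standard form, the trivial action, and Hodge type $(1,1)$. By Lagrange's four-square theorem there is a vector $w=(1,w_2,\dots,w_5)$ with $w^2=-\ell^2$. The vector $\ell+w\in\Lambda_i\oplus\Z^5$ is isotropic and invariant, and it pairs to $-1$ with a lattice vector. Hence
\[W_i=(\ell+w)^\perp/\Z(\ell+w)\]
is a lattice of signature $(2,b_2(Y_i)+1)$ with $|\disc W_i|=|\disc\Lambda_i|$. By Theorem \ref{thm:em}, it belongs to a finite list. It underlies a variation of K3 type with Hodge line $H^{2,0}(Y_i)$, and $W_{i,\Q}\simeq\Lambda_{i,\Q}\oplus\Q^3$ as representations.

By Lemma \ref{lem:monodromy}, there are finitely many possibilities for the monodromy groups of $W$ and $W_i$. These representations are semisimple \cite{Del}, so they determine the rational representations $H^1(A,\Q)$ and $\Lambda_{i,\Q}$. By the Jordan--Zassenhaus theorem, each of these contains finitely many invariant lattices up to isomorphism. This completes the step.

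\smallskip
\emph{Step 3. An invariant polarisation on $A$.}
Let $I=(\bigwedge^2H^1(A,\Z))^\pi$. It contains an ample class. By \eqref{eq:hodge}, the ample classes in $I_\R$ form a connected component of the set of non-degenerate forms in $I_\R$. This set has finitely many components, and each is an open cone, hence contains a point of $I$. Choose such a point in each component, for each of the finitely many modules of Step 2. One of them is an invariant polarisation of $A$, and its Pfaffian is bounded.

\smallskip
\emph{Step 4. An invariant big class on $Y_i$.}
Let $I_i=\Lambda_i^{\pi_i}$. Its orthogonal complement is the intersection of $\Lambda_i$ with the sum of the non-trivial isotypic components of $\Lambda_{i,\Q}$. Thus the index of $I_i\oplus I_i^\perp$ in $\Lambda_i$ depends only on the module $\Lambda_i$, and it is bounded by Step 2. It follows that $\disc I_i$ is bounded, so $I_i$ belongs to a finite list of lattices. It contains an ample class, and consists of classes of type $(1,1)$. Hence it contains a class $y$ in the positive cone with $y^2$ bounded.

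The reflections in the prime exceptional divisors of $Y_i$ are integral. The group that they generate acts on the positive cone, with the closed movable cone as a fundamental chamber \cite[Section 6]{Mar}. So the orbit of $y$ meets that chamber in exactly one point $y'$. The group $\pi_i$ preserves both the chamber and the set of reflections, and it fixes $y$. Therefore it fixes $y'$. As $y'$ lies in the closed movable cone, its volume is given by the Fujiki relation. It is positive and bounded.

\smallskip
\emph{Step 5. Descent.}
Choose one index $i$ in each $\pi$-orbit of factors, and transport $y'$ to the other factors of that orbit. Adding these classes to the class of Step 3, we obtain a $\pi$-invariant big class of bounded volume on $\widetilde F$. Its push-forward $L$ to $F$ is integral, monodromy-invariant and big, of bounded volume. Since $q(F)=0$, it is the class of a Galois-invariant line bundle on the geometric generic fibre.

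By \cite[Corollary 1.4]{Bir23a}, applied on a minimal model of $L$, the system $|aL|$ is birational for a bounded integer $a$. In particular,
\[0<h^0(F,aL)\leq\vol(aL)+\dim F.\]
The obstruction to descending $aL$ to the generic fibre is the class of a Severi--Brauer variety, which is a form of $|aL|$. It is killed by $h^0(F,aL)$. Hence a bounded multiple of $L$ is the class of a divisor on the generic fibre. Its closure is the required Weil divisor.
\end{proof}

\section{From bounded degree to finitely many orbits}\label{s:orbits}

\begin{prop}\label{prop:orbits}
Fix $v$ and $r$. Consider the pairs $(g,H)$, where $g:X\dashrightarrow S$ is a rational fibration of degree at most $v$, and $H$ is a very ample class on $S$ with $H^{\dim S}\leq r$. These pairs form finitely many $\Bir(X)$-orbits.
\end{prop}

\begin{proof}
Let $L$ be a Weil divisor with $0<\vol(L|_F)\leq v$, and let $g_1:X_1\to S$ be its ample model over $S$, which exists by \cite{BCHM}. The map $X\dashrightarrow X_1$ is a birational contraction. The variety $X_1$ has canonical singularities and trivial canonical divisor.

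By Theorem \ref{thm:jjz}, there is a normal projective variety $X_2$, isomorphic to $X_1$ in codimension one, with a very ample divisor $D$ such that $D^n$ and $D^{n-1}\cdot H_2$ are bounded in terms of $n,v,r$. Here $H_2$ is the transform of a general member of $|g_1^*H|$.

The pull-back $D_X$ of $D$ under the birational contraction $X\dashrightarrow X_2$ is a big movable Weil divisor with $R(X,D_X)=R(X_2,D)$. Its volume is the bounded integer $D^n$. By Theorem \ref{thm:ser}, after applying an element of $\Bir(X)$, we may assume that the class of $D_X$ belongs to a fixed finite set. This class determines $X\dashrightarrow X_2$ and $D$.

Effective divisors of bounded degree on a fixed $X_2$ form finitely many algebraic equivalence classes. Since $q(X)=0$, these are linear equivalence classes. Finally, the class of $H_2$ determines $(g,H)$, because $R(X_2,H_2)=R(S,H)$.
\end{proof}

\begin{prop}\label{prop:below}
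Let $g_0:X\dashrightarrow S_0$ be a rational fibration. Consider the rational fibrations $f=\psi\circ g$, where $g:X\dashrightarrow S$ is birationally equivalent to $g_0$ and $\psi:S\to S_f$ is a contraction morphism. They form finitely many $\Bir(X)$-orbits.
\end{prop}

\begin{proof}
\emph{Step 1. A common model for the bases.}
Let $\mathcal E$ be the set of divisorial valuations that are exceptional over $S_0$ and are prime divisors on one of the varieties $S$. Each of them is dominated by a prime divisor of $X$ whose image in $S_0$ has codimension at least two. There are finitely many such prime divisors, so $\mathcal E$ is finite. The discriminant b-divisor $B$ has non-negative coefficient at each element of $\mathcal E$, because $B_S\ge0$ for every $S$.

Let $\widetilde S\to S_0$ be a sufficiently high resolution, on which all elements of $\mathcal E$ appear. As in \cite[Theorem 4.1]{Amb}, there is an effective divisor $\Theta\sim_\Q M_{\widetilde S}$ such that $(\widetilde S,B_{\widetilde S}+\Theta)$ is sub-klt. Its push-forward is a klt Calabi--Yau pair on $S_0$, for which every element of $\mathcal E$ has log discrepancy at most one.

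By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $T\to S_0$ extracting exactly $\mathcal E$. It carries a klt pair $(T,\Delta)$ with $\Delta\geq0$ and $K_T+\Delta\sim_\Q0$. The variety $T$ is rationally connected. Every prime divisor of $T$ is dominated by a prime divisor of $X$, and every map $T\dashrightarrow S$ is a birational contraction.

\smallskip
\emph{Step 2. Finitely many abstract morphisms.}
Let $H_f$ be very ample on $S_f$. Its pull-back to $T$ is movable. It has section ring $R(S_f,H_f)$, since $T\dashrightarrow S$ is a birational contraction and $\psi$ has connected fibres. Passing to a good minimal model of this divisor, we obtain a small $\Q$-factorial modification $T'$ of $T$ and a contraction $\psi':T'\to S_f$.

Apply Theorem \ref{thm:xu} to $T$, and then to each of its finitely many small $\Q$-factorial modifications. The morphisms $\psi'$ fall into finitely many isomorphism classes. We can therefore choose $H_f$, and a very ample divisor $H$ on $T'$, so that $H-\psi'^*H_f$ is ample and $H^{\dim T}$ is bounded independently of $f$.

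\smallskip
\emph{Step 3. Finitely many orbits.}
By Lemma \ref{lem:base}, the map $g':X\dashrightarrow T'$ is a rational fibration. It is birationally equivalent to $g_0$, so its degree is bounded independently of $f$. By Proposition \ref{prop:orbits}, the pairs $(g',H)$ form finitely many $\Bir(X)$-orbits.

For a fixed pair $(g',H)$, only finitely many nef integral classes $N$ on $T'$ have $H-N$ ample. The numerical class $N=\psi'^*H_f$ determines $\psi'$, and hence $f=\psi'\circ g'$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $h\in\mathcal F$ have general fibre $F$. In the first three steps we write $h=\psi\circ g$, where $\psi$ is a contraction morphism and $g$ is a rational fibration. We do so in such a way that the $g$ belong to finitely many birational equivalence classes modulo $\Bir(X)$. Proposition \ref{prop:below} then gives the first assertion.

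\smallskip
\emph{Step 1. Condition \textup{(ii)}.}
Write a split Galois cover of $F$ as $A\times Y\times Y'$. Here $Y$ is the product of the symplectic factors with $b_2\geq5$, and $Y'$ is the product of the remaining simply connected factors. The Galois group $\Gamma$ acts on $Y'$ and the projection is equivariant \cite{Bea}. This gives a contraction $F\to Y'/\Gamma$, whose general fibre $F_0$ is of split type and of positive dimension. The contraction is canonical, so it is defined on the generic fibre of $h$. By Lemma \ref{lem:extend}, we have $h=\psi\circ g$, where $g$ has general fibre $F_0$.

If $q(F_0)=0$, then $g$ has bounded degree by Proposition \ref{prop:pol}. If $q(F_0)>0$, then $\Aut^0(F_0)$ is an abelian variety of dimension $q(F_0)$, acting with finite stabilisers. The quotient map is a canonical contraction whose general fibre is an abelian variety. Applying Lemma \ref{lem:extend} again, we replace $g$ by a rational fibration with this abelian variety as general fibre. It has bounded degree by Theorem \ref{thm:efgms}.

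In both cases, the general fibre of $g$ is smooth with bounded Betti numbers. By Lemma \ref{lem:bddbase}, $g$ is birationally equivalent to a rational fibration whose base has a very ample divisor of bounded volume. Proposition \ref{prop:orbits} gives the required finiteness.

\smallskip
\emph{Step 2. Condition \textup{(i)}.}
If $q(F)>0$, then $F$ has an abelian factor and Step 1 applies. If $q(F)=0$, take $g=h$ and apply Theorem \ref{thmC}.

\smallskip
\emph{Step 3. Condition \textup{(iii)}.}
Let $h$ and $h'$ be maximal, with bases of dimension less than $n/2$. The image of $(h,h')$ has dimension less than $n$. Its Stein factorisation is therefore a fibration through which both $h$ and $h'$ factor. By maximality, all three have the same general fibres. So there is at most one birational equivalence class, and we take $g=h$.

\smallskip
\emph{Step 4. Automorphisms, under \textup{(i)} with $q(F)=0$.}
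Fix an ample divisor $L$ on $X$. By Theorem \ref{thmC}, the number $\vol(L|_F)$ takes finitely many values. By the first assertion, the bases form finitely many isomorphism classes, so they carry very ample divisors $H$ of bounded volume.

The last part of Theorem \ref{thm:jjz} gives, for each $h$, a very ample divisor $D$ on $X$ itself with $D^n$ and $D^{n-1}\cdot h^*H$ bounded. By Theorem \ref{thm:ser}, an automorphism of $X$ moves the class of $D$ into a fixed finite set. Only finitely many possibilities then remain for the class of $h^*H$, and this class determines $h$.

\smallskip
\emph{Step 5. Automorphisms, when $F$ is of split type.}
By the first assertion, it suffices to consider the fibrations $h_j=h\circ\gamma_j:X\to S$ with $h$ fixed and $\gamma_j\in\Bir(X)$. Each of them is a minimal model of $h:X\to S$ over $S$.

We apply \cite[Theorem A]{Fau}. It gives finitely many minimal models over $S$, up to isomorphism over $S$, when the very general fibre is a free finite quotient of a product of an abelian variety and of symplectic manifolds $Y_i$ with $b_2\geq5$. It has two hypotheses on each $Y_i$: the rational classes in the closed movable cone are effective, and every MMP for a klt pair on $Y_i$ terminates with a good minimal model. Both follow from the SYZ conjecture (Theorem \ref{thm:em}) and from \cite{LP}, exactly as in the proof of \cite[Corollary B]{Fau}.

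An isomorphism over $S$ between $h_i$ and $h_j$ is an automorphism of $X$ carrying one to the other. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Let $Z$ be the union of the uniruled prime divisors of $X$. By Lemma \ref{lem:uniruled}, every fibration of $X$ satisfies condition (i). Now apply Theorem \ref{thmA}.
\end{proof}

\end{document}
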